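\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\M}{\operatorname{M}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\fS}{\mathfrak S}
\newcommand{\csing}{c_\Lambda^{\operatorname{sing}}}

\title[Quantitative Oppenheim without a Diophantine condition]{Quantitative Oppenheim in signature $(2,2)$\\ without a Diophantine condition}
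\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula in the quantitative Oppenheim problem for every irrational quadratic form of signature $(2,2)$. It has one additional term, which comes from a nearby rational split form. We deduce a necessary and sufficient condition for the asymptotic of Eskin--Margulis--Mozes, and another for Poisson pair correlation in the spectrum of a rectangle.
\end{abstract}

\maketitle

\section{Introduction}

Call a real quadratic form \emph{irrational} if no nonzero multiple of it has rational coefficients. Margulis \cite{Mar} proved Oppenheim's conjecture that a nondegenerate indefinite irrational form $Q$ in $n\ge3$ variables takes a dense set of values on $\Z^n$. The quantitative problem is to count the integer vectors with $\|x\|<T$ and $a<Q(x)<b$. Dani and Margulis \cite{DM} showed that the volume of this region is an asymptotic lower bound. Eskin, Margulis and Mozes \cite{EMM98} proved the matching upper bound outside signatures $(2,1)$ and $(2,2)$, where it can fail. In \cite{EMM05} they obtained the asymptotic in signature $(2,2)$ for forms whose distance to rational split forms is bounded below by a power of the height. Kim \cite{Kim} treated signature $(2,1)$ under a similar hypothesis, and Kim and Oh \cite{KO} reproved the $(2,2)$ theorem as a statement about determinants on lattices in $\M_2(\R)$.

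Here we remove the Diophantine hypothesis in signature $(2,2)$. We find the count up to $o(T^2)$ for every irrational form, and so determine exactly when the conclusion of \cite[Theorem~1.3]{EMM05} and \cite[Theorem~1.1]{KO} is true.

We use the setting of \cite{KO}. Let $\Lambda<\M_2(\R)$ be a unimodular lattice, let $Q=\det$, and let $\Omega$ be the open unit ball of any norm $\|\cdot\|$. For $a<b$ put
$$
S_T=\{x\in T\Omega:\ a<Q(x)<b\},\qquad N_\Lambda(a,b;T)=\#(\Lambda\cap S_T),
$$
and let $N^\times_\Lambda(a,b;T)$ count those points of $\Lambda\cap S_T$ with $Q(x)\ne0$.

\subsection*{Main theorem}

Fix a basis of $\Lambda$. Coefficients of a quadratic form $P$ on $\M_2(\R)$ are taken in this basis, and $|P|$ is their Euclidean norm. The lattice is \emph{determinant-rational} if $Q$ is not irrational. Let $\cS$ be the set of forms with coprime integer coefficients that are equivalent over $\mathbb Q$ to $x_1x_4-x_2x_3$. For $P\in\cS$, define the distance to $Q$ and the singular series by
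$$
\eps(P)=\left|\frac{Q}{|Q|}-\frac{P}{|P|}\right|,
\qquad
\fS(P)=\prod_p\Bigl(1-\frac1p\Bigr)\sigma_p(P),
$$
where $\sigma_p(P)=\lim_k p^{-3k}\#\{x\in\Lambda/p^k\Lambda:P(x)\equiv0 \bmod p^k\}$. For a real form $P$ of signature $(2,2)$, let $\mu_P$ be the measure on $\{P=0\}$ given by $\int f\,d\mu_P=\lim_{t\to0}(2t)^{-1}\int_{|P(x)|<t}f(x)\,dx$.

If $Q$ is irrational, the set $\cI$ of $\Lambda$-rational two-planes on which $Q$ vanishes has at most four elements \cite[Lemma~10.3]{EMM05}. Set
$$
C_\Omega=\mu_Q(\Omega),\qquad
\csing=\sum_{V\in\cI}\frac{\area(V\cap\Omega)}{\operatorname{covol}_V(\Lambda\cap V)}.
$$
Nonproportional integral forms satisfy
\begin{equation}\label{eq:gap}
\left|\frac{P}{|P|}-\frac{P'}{|P'|}\right|\ge\frac1{|P||P'|}.
\end{equation}
Hence, for large $T$, at most one $P\in\cS$ has $|P|\le T^{1/3}$ and $\eps(P)\le T^{-1}$. We call it $P_T$. Terms involving $P_T$ are omitted when it does not exist.

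\begin{theorem}\label{thm:main}
Suppose that $\Lambda$ is not determinant-rational. For every $a<b$, as $T\to\infty$,
$$
N_\Lambda(a,b;T)=\bigl(C_\Omega(b-a)+\csing\mathbf 1_{\{0\in(a,b)\}}\bigr)T^2
+\fS(P_T)\,\mu_{P_T}(S_T)\log T+o(T^2).
$$
\end{theorem}

The new term is the Hardy--Littlewood prediction for the number of zeros of $P_T$ in $S_T$. Its size is governed by
$$
\omega=\frac{|Q|}{2}\limsup_{P\in\cS,\ \eps(P)\to0}\ \frac{\fS(P)}{|P|}\log\frac1{\eps(P)}\ \in[0,\infty].
$$

\begin{theorem}\label{thm:criterion}
Suppose that $\Lambda$ is not determinant-rational.
\begin{enumerate}
\item[(i)] Each of the following statements is equivalent to $\omega=0$:
\begin{align}
N_\Lambda(a,b;T)&\sim\bigl(C_\Omega(b-a)+\csing\mathbf 1_{\{0\in(a,b)\}}\bigr)T^2&&\text{for all }a<b;\label{eq:full}\\
N^\times_\Lambda(a,b;T)&\sim C_\Omega(b-a)T^2&&\text{for all }a<b.\label{eq:nonsing}
\end{align}
\item[(ii)] If $a<0<b$, then $T^{-2}N_\Lambda(a,b;T)$ has lower limit $C_\Omega(b-a)+\csing$ and upper limit $C_\Omega(b-a+\omega)+\csing$.
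\item[(iii)] One always has $N_\Lambda(a,b;T)=o(T^2\log T)$. If $0\notin[a,b]$, then $N_\Lambda(a,b;T)\sim C_\Omega(b-a)T^2$ as $T\to\infty$ outside a set of logarithmic density zero.
\end{enumerate}
\end{theorem}

\subsection*{Quadratic-form formulation}

Every form of signature $(2,2)$ on $\R^4$ is a positive multiple of $\det\circ L$ with $L$ volume-preserving. Both theorems are unchanged when $Q,a,b$ are multiplied by the same positive number. They therefore hold as stated for $\Lambda=\Z^4$ and any irrational $Q$ of signature $(2,2)$.

The hypothesis of \cite{EMM05,KO} says that $\log(1/\eps(P))=O(\log|P|)$. It can be weakened to an exponential condition, with an optimal exponent.

\begin{cor}\label{cor:third}
Let $Q$ be irrational of signature $(2,2)$. If
$$
\log(1/\eps(P))=o(|P|^{1/3})\qquad(P\in\cS,\ |P|\to\infty),
$$
then \eqref{eq:full} and \eqref{eq:nonsing} hold. On the other hand, for each $c>0$ both fail for some irrational $Q$ that satisfies $\log(1/\eps(P))\le c|P|^{1/3}$ for all but finitely many $P\in\cS$.
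\end{cor}

For irrational $\vartheta>0$, let $\lambda_1<\lambda_2<\cdots$ be the numbers $m^2+\vartheta n^2$ with integers $m,n\ge1$. They are the Dirichlet eigenvalues of a rectangle. Their pair correlation is \emph{Poisson} if, for all $a<b$,
$$
\lim_{Y\to\infty}\frac1Y\#\{(i,j):i\ne j,\ \lambda_i,\lambda_j<Y,\ a<\lambda_i-\lambda_j<b\}=\frac{\pi^2}{16\vartheta}(b-a).
$$
Sarnak \cite{Sar} proved the analogous statement for almost every flat torus, and \cite{EMM05} covers every $\vartheta$ that is not a Liouville number. Let
$$
\tau^*(n)=\prod_{\ell^k\parallel n}\Bigl(1+k\,\frac{\ell-1}{\ell+1}\Bigr),
$$
where $\ell$ runs over primes. This is at most the number of divisors of $n$.

\begin{cor}\label{cor:rect}
Let $p_n/q_n$ be the convergents of $\vartheta$. The pair correlation of $(\lambda_i)$ is Poisson if and only if
$$
\lim_{n\to\infty}\frac{\tau^*(p_nq_n)\log q_{n+1}}{q_n}=0.
$$
\end{cor}

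We take from \cite{EMM05} the notion of a quasi-null plane and the principle that many such planes force a split approximation. From \cite{KO} we take the cofactor construction of that approximation and the fiber kernel used in counting, which goes back to \cite{EMM98}. The new steps are to show that a single split form accounts for the relevant planes at all scales up to $T$, and to evaluate its contribution uniformly. We also give a short proof of the cusp estimate for the remaining planes. It yields every exponent below $2$, where \cite[Theorem~2.6]{EMM05} has $1.04$.

Our results give no rate of convergence. Under Diophantine hypotheses, polynomial rates are known for flat tori \cite{LMW}, with a secondary term from at most two exceptional planes. See \cite{Lin} for effective equidistribution in signature $(2,2)$.

\subsection*{Organization of the paper}
Section~\ref{s:notation} fixes notation and describes the argument. Section~\ref{s:moment} proves the moment bound. Section~\ref{s:quasi} relates quasi-null planes to $P_T$, and Section~\ref{s:split} sums over the isotropic planes of a split form. Section~\ref{s:regular} counts the points outside all these planes. Section~\ref{s:completion} proves the theorems and corollaries.

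\section{Notation and proof ideas}\label{s:notation}

\subsection*{Notation}
From now on $\Lambda$ is not determinant-rational. Thus $|P|\to\infty$ as $\eps(P)\to0$, and in particular $|P_T|\to\infty$. Implied constants may depend on $\Lambda$, its basis, $\Omega$, $a$, $b$, and on fixed exponents and test functions. They do not depend on $T$ or $P$ unless this is indicated.

Write $x=\left(\begin{smallmatrix}x_1&x_2\\x_3&x_4\end{smallmatrix}\right)=\sum x_ie_i$ and $u\otimes v=uv^{\intercal}$. Euclidean norms on $\M_2(\R)$ and its exterior powers are denoted by $|\cdot|$. The group $H=\SL_2(\R)\times\SL_2(\R)$ acts by $x\mapsto g_1xg_2^{\intercal}$. Put $e_{ij}=e_i\wedge e_j$. To $x$ and to $w=\sum_{i<j} w_{ij}e_{ij}$ we attach the polynomials
\begin{gather*}
p_x(\xi,\zeta)=x_4+x_2\xi+x_3\zeta+x_1\xi\zeta,\\
f^c_w(\xi)=w_{34}+(w_{14}-w_{23})\xi+w_{12}\xi^2,\qquad
f^r_w(\zeta)=w_{24}+(w_{14}+w_{23})\zeta+w_{13}\zeta^2.
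\end{gather*}
The subspaces $\mathcal M_c=\{f^r_w=0\}$ and $\mathcal M_r=\{f^c_w=0\}$ are $H$-invariant and complementary. They are orthogonal for the inner product and for the wedge pairing. We write $w=w_c+w_r$ accordingly.

Let $u_\xi=\left(\begin{smallmatrix}1&0\\\xi&1\end{smallmatrix}\right)$. For $z=(\xi,\zeta)$ and $l,l'>0$, the element
$$
g=g(l,l',z)=\bigl(\diag(l^{1/2},l^{-1/2})u_\xi,\ \diag(l'^{1/2},l'^{-1/2})u_\zeta\bigr)\in H
$$
satisfies
\begin{equation}\label{eq:rescale}
\begin{gathered}
p_{gx}(s,s')=(ll')^{-1/2}p_x(\xi+ls,\zeta+l's'),\\
f^c_{gw}(s)=l^{-1}f^c_w(\xi+ls),\qquad f^r_{gw}(s)=l'^{-1}f^r_w(\zeta+l's).
\end{gathered}
\end{equation}
Put $g_{T,z}=g(1/T,1/T,z)$ and $R_0=[-\frac12,\frac12)^2$.

A \emph{plane} is a two-dimensional subspace. If $w$ is a Pl\"ucker vector of a plane $V$, the Pl\"ucker relation says that $f^c_w$ and $f^r_w$ have the same discriminant $\disc w$, which is $H$-invariant. Set
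\begin{equation}\label{eq:defect}
d(V)=\frac{\min\{|w_c|,|w_r|\}}{|w|},\qquad\text{so that}\qquad|\disc w|^{1/2}\ll d(V)|w|.
\end{equation}
The plane is \emph{$P$-isotropic} if $P|_V=0$. It is $Q$-isotropic exactly when $d(V)=0$, that is, when $V=u\otimes\R^2$ or $V=\R^2\otimes v$. For a rational (meaning $\Lambda$-rational) plane, $w_V$ is the wedge of a basis of $\Lambda\cap V$. The \emph{scale} of $V$ is the power $A$ of $2$ with $A\le|w_V|<2A$; always $A\gg1$.

\begin{lem}[Estimates in one plane]\label{lem:plane}
Let $V$ be a plane with Pl\"ucker vector $w$, and let $T\ge1$.
\begin{enumerate}
\item[(i)] $\area(V\cap S_T)\ll\min\{T^2,\,Td(V)^{-1/2}\}$.
\item[(ii)] If $V$ is rational and $S$ is $S_T$ or $T\Omega$, then
$$\#(\Lambda\cap V\cap S)=\area(V\cap S)/|w_V|+O(T).$$
\item[(iii)] If $V$ contains $x$ with $|x|\ll1$ and $|x_1|\gg1$, then $|w|\ll|w_{12}|+|w_{13}|+|\disc w|^{1/2}$.
\end{enumerate}
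\end{lem}

\begin{proof}
(i) Take $w=x\wedge y$ with $x,y$ orthonormal. We have
$$\det\bigl(p_y(z)x-p_x(z)y\bigr)=-f^c_w(\xi)f^r_w(\zeta).$$
This is immediate at $z=0$ and follows in general from \eqref{eq:rescale}. Taking the supremum over $z\in R_0$ shows that $Q|_V$ has an eigenvalue of size $\gg d(V)$. Each line in the corresponding direction meets $\{a<Q<b\}$ in length $\ll d(V)^{-1/2}$.

(ii) The boundary of $V\cap S$ lies in $O(1)$ convex arcs of length $O(T)$. The map taking a reduced basis of $\Lambda\cap V$ to the standard basis of $\Z^2$ has norm $O(1)$, because nonzero vectors of $\Lambda$ have length $\gg1$. So the image of the boundary meets $O(T)$ unit squares.

(iii) Write $w=x\wedge y$ with $y_1=0$, and put $m=|w_{12}|+|w_{13}|\asymp|y_2|+|y_3|$. Then $\disc w=x_1^2y_4^2+O(m|y|)$. Hence $|y|^2\ll|\disc w|+m|y|$, which gives the claim.
\end{proof}

Let $X$ be the space of unimodular lattices in $\M_2(\R)$, with invariant probability measure $m_X$. For $\Delta\in X$, let $\alpha_i(\Delta)^{-1}$ be the least covolume of a rank-$i$ subgroup. Put
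$$\beta=\max\{\alpha_1,\alpha_3\},\qquad\alpha=\max\{\beta,\alpha_2\}.$$
Both are $\gg1$.

\begin{lem}[Short vectors and short planes]\label{lem:gon}
Let $\Delta\in X$ and $0<r\ll1$.
\begin{enumerate}
\item[(i)] If the vectors of $\Delta$ of length at most $r$ span $U$, their number is $\ll\operatorname{covol}_U(\Delta\cap U)^{-1}\ll\alpha(\Delta)$.
\item[(ii)] The number of $\Delta$-rational planes of covolume at most $r$ is $\ll\mathbf 1_{\{\alpha_2(\Delta)\ge1/r\}}+r^2\beta(\Delta)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
A lattice with successive minima $s_i$ has $\asymp\prod_i\max\{1,r/s_i\}$ vectors of length at most $r$. With Minkowski's second theorem this gives (i).

Let $s_1\le\dots\le s_4$ be the minima of $\Delta$, so that $s_1s_2s_3s_4\asymp1$. The minima of $\wedge^2\Delta$ are comparable to the products $s_is_j$ with $i<j$. If there are at least two planes in (ii), two of these minima are at most $r$. The number of vectors of $\wedge^2\Delta$ of length at most $r$ is then
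$$
\ll r^2\prod_{i<j}\max\{1,(s_is_j)^{-1}\}
\asymp\frac{r^2}{s_1s_2\cdot s_1s_3\cdot\min\{s_1s_4,s_2s_3\}}\asymp r^2\beta(\Delta)^2.\qedhere
$$
\end{proof}

\subsection*{Proof ideas}
Fix $0<\eta<1$, small enough for Lemma~\ref{lem:three}. A rational plane is \emph{quasi-null} if
$$d(V)|w_V|^2\le\eta.$$
We count separately the points inside and outside such planes.

For the points outside, we need a moment bound along $g_{T,z}\Lambda$. A plane with $|w_c|\asymp A$ and $|w_r|\asymp B$, where $A,B\ge1$, is examined on a rectangle of parameters $z$ with sides $1/A$ and $1/B$. In other words, the two factors of $H$ are run for different times. If the plane later becomes short, it has bounded covolume at that moment, and Lemma~\ref{lem:gon}(ii) limits the number of such planes.

For the points inside, Lemma~\ref{lem:plane}(i) lets us discard planes with $d(V)>T^{-3/2}$. Apart from a sparse family, the others are $P_T$-isotropic. Each dyadic scale of $P_T$-isotropic planes contributes little, but there are about $\log T$ scales, and together they produce the new term.

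\section{Uniform moment bounds}\label{s:moment}

In this section $\Prob$ and $\E$ refer to a uniformly distributed point $z\in R_0$. For $m,n\ge0$, cut $R_0$ into equal rectangles with sides $2^{-m}$ and $2^{-n}$, and let $R_{m,n}(z)$ be the one containing $z$. For a rectangle $R=I\times J$ with center $z_R$, put $g_R=g(|I|,|J|,z_R)$, and write $\alpha(R)$ for $\alpha(g_R\Lambda)$, and likewise for $\alpha_i$ and $\beta$. Define
$$
|x|_R=|R|^{-1/2}\sup_R|p_x|,\qquad
|w|_R=\max\Bigl\{|I|^{-1}\sup_I|f^c_w|,\ |J|^{-1}\sup_J|f^r_w|\Bigr\}.
$$
By \eqref{eq:rescale}, $|x|_R\asymp|g_Rx|$ and $|w|_R\asymp|g_Rw|$.

For a nonzero polynomial $f$ of degree at most $k\in\{1,2\}$ on an interval $I$, we use the standard estimates
\begin{equation}\label{eq:sub1}
\bigl|\{\xi\in I:|f(\xi)|\le t\sup\nolimits_I|f|\}\bigr|\ll t^{1/k}|I|,\qquad
\sup_{I'}|f|\gg\Bigl(\frac{|I'|}{|I|}\Bigr)^k\sup_I|f|,
\end{equation}
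where $I'\subset I$ is a subinterval. In particular, halving a side of $R$ changes $|\cdot|_R$ by a bounded factor. Also, for $x\ne0$ and $0<\nu<1$,
\begin{equation}\label{eq:sub2}
\bigl|\{z\in R:|p_x(z)|\le t\sup\nolimits_R|p_x|\}\bigr|\ll_\nu t^\nu|R|.
\end{equation}
To see this, normalize the supremum to be $1$, attained at $(\xi_0,\zeta_0)$. For fixed $\xi$, the proportion of admissible $\zeta$ is $\ll(t/|p_x(\xi,\zeta_0)|)^\nu$. The mean of $|p_x(\xi,\zeta_0)|^{-\nu}$ over $I$ is bounded.

\begin{prop}[Two-parameter moments]\label{prop:twopar}
For $0<s<1$ and $0<p<2$,
$$
\sup_{m,n}\E\,\alpha(R_{m,n}(z))^s<\infty,\qquad\sup_{m,n}\E\,\beta(R_{m,n}(z))^p<\infty.
$$
\end{prop}

\begin{proof}
Fix $s$ and $N$, and let $\mathsf M=\max_{m,n\le N}\E\,\alpha(R_{m,n}(z))^s$. This is finite and $\gg1$. All constants below are independent of $N$.

Given $m,n\le N$, fix a path from $(0,0)$ to $(m,n)$ that raises one coordinate by $1$ at each step. It gives rectangles $R_0\supset R_1\supset\dots\supset R_k=R_{m,n}(z)$ containing $z$. Write $R_i=I_i\times J_i$. Conditionally on $R_i$, the point $z$ is uniform in $R_i$. Let $\delta>0$ be small in terms of $\Lambda$.

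\smallskip\noindent\emph{Degrees $1$ and $3$.}
Let $c_0$ be the minimum of $|x|_{R_0}$ on $\Lambda\smallsetminus\{0\}$. If $\alpha_1(R_k)\ge1/\delta$, some nonzero $x\in\Lambda$ has $|x|_{R_k}\ll\delta$. Let $R_{k-j}$ be the last rectangle on which its norm is at least $c_0$. Then $j\ge1$, $|x|_{R_{k-j}}\asymp1$, and
$$
|p_x(z)|\le\sup_{R_k}|p_x|\ll\delta2^{-j/2}\sup_{R_{k-j}}|p_x|.
$$
By \eqref{eq:sub1}, applied in each variable, the ratio of the two suprema is $\gg2^{-j}$. Hence $2^{-j/2}\ll\delta$. Given $R_{k-j}$, there are $\ll\alpha(R_{k-j})$ possible vectors $x$. Using \eqref{eq:sub2} and $\min\{1,t\}\le t^s$, we get
$$
\Prob(\alpha_1(R_k)\ge1/\delta)\ll\sum_{2^{-j/2}\ll\delta}\E\min\{1,(\delta2^{-j/2})^\nu\alpha(R_{k-j})\}\ll\delta^{2\nu s}\mathsf M.
$$
Let $\Lambda^*$ be the dual of $\Lambda$ for the $H$-invariant pairing $x_1y_4+x_4y_1-x_2y_3-x_3y_2$. Then $\alpha_i(g\Lambda^*)=\alpha_{4-i}(g\Lambda)$ for $g\in H$, so the same bound holds for $\alpha_3$. As $\nu<1$ is arbitrary,
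\begin{equation}\label{eq:beta}
\max_{m,n\le N}\E\,\beta(R_{m,n}(z))^p\ll_p\mathsf M\qquad(0<p<2s).
\end{equation}

\smallskip\noindent\emph{Degree $2$.}
Put $r=\delta^{1/2}$. If $\alpha_2(R_k)\ge1/\delta$, some $w=w_V$ has $|w|_{R_k}\ll r^2$. Let $R_i$ be the last rectangle with $|w|_{R_i}\ge r$. Then $i<k$ and $|w|_{R_i}\ll r$. Suppose that the next step halves $I_i$; the other case is symmetric. This step leaves the $f^r$-term of the norm unchanged, so $\sup_{I_i}|f^c_w|\ge r|I_i|$.

Write $|I_k|=2^{-j}|I_i|$. Since the step after $i$ halves $I_i$, the integer $j$ determines $i=i(j)$. We have
$$
|f^c_w(\xi)|\le\sup_{I_k}|f^c_w|\ll r2^{-j}\sup_{I_i}|f^c_w|.
$$
By \eqref{eq:sub1}, this forces $2^{-j}\ll r$, and for given $R_i$ and $w$ it has conditional probability $\ll\rho_j:=(r2^{-j})^{1/2}$. Apply Lemma~\ref{lem:gon}(ii), Markov's inequality, and \eqref{eq:beta} with $p=3s/2$:
\begin{align*}
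\Prob(\alpha_2(R_k)\ge1/\delta)
&\ll\sum_{2^{-j}\ll r}\Bigl(\rho_j\Prob\bigl(\alpha_2(R_{i(j)})\gg1/r\bigr)+\E\min\{1,\rho_jr^2\beta(R_{i(j)})^2\}\Bigr)\\
&\ll\mathsf M\sum_{2^{-j}\ll r}\bigl(\rho_jr^s+(\rho_jr^2)^{3s/4}\bigr)
\ll\bigl(\delta^{(1+s)/2}+\delta^{9s/8}\bigr)\mathsf M.
\end{align*}

Together with \eqref{eq:beta}, this gives $\Prob(\alpha(R_k)\ge1/\delta)\ll\delta^{s+c}\mathsf M$, where $c=\min\{(1-s)/2,s/8\}$. Hence $\mathsf M\le K^s+O(K^{-c}\mathsf M)$ for all large $K$. Fixing $K$ large bounds $\mathsf M$ independently of $N$. The second assertion follows from \eqref{eq:beta} with $s>p/2$.
\end{proof}

For $g\in H$, define the modified height
$$
\widehat\alpha(g)=\max\Bigl\{\beta(g\Lambda),\ \sup_{V\text{ rational, not quasi-null}}|gw_V|^{-1}\Bigr\}.
$$

\begin{theorem}[Uniform moment bound]\label{thm:moment}
For $0<s<1$ and $0<p<2$,
$$
\sup_{T\ge1}\E\,\alpha(g_{T,z}\Lambda)^s<\infty,\qquad\sup_{T\ge1}\E\,\widehat\alpha(g_{T,z})^p<\infty.
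$$
\end{theorem}

\begin{proof}
If $2^n\asymp T$ and $R=R_{n,n}(z)$, then $g_{T,z}g_R^{-1}$ is bounded. So Proposition~\ref{prop:twopar} handles $\alpha$ and $\beta$. It remains to show, for each $p<2$, that the probability that $|g_{T,z}w_V|\le\delta$ for some $V$ that is not quasi-null is $\ll\delta^p$. Here $0<\delta<1$.

Let $w=w_V$, and assume by symmetry that $|w_r|\le|w_c|$. Choose powers $A,B$ of $2$ with $A\le|w_c|<2A$ and $B\le|w_r|<2B$. Then $A\gg1$ and $B\le A$. Since $V$ is not quasi-null, $AB\gg1$. If $|g_{T,z}w|\le\delta$, then \eqref{eq:rescale} gives
\begin{equation}\label{eq:taylor}
|f^c_w(\xi)|\ll\delta/T,\qquad|(f^c_w)'(\xi)|\ll\delta,\qquad|(f^c_w)''|\ll\delta T,
\end{equation}
and the same for $f^r_w$ at $\zeta$. In particular $A\ll\delta T$.

Put $A'=\max\{A,1\}$ and $B'=\max\{B,1\}$, and let $R$ be the dyadic rectangle with sides $1/A'$ and $1/B'$ containing $z$. The second derivatives of $f^c_w$ and $f^r_w$ are $O(A)$ and $O(B)$. So Taylor's formula and \eqref{eq:taylor} give $|w|_R\ll1$. By Lemma~\ref{lem:gon}(ii), only $O(\beta(R)^2)$ planes can occur for given $A$, $B$ and $R$. For each of them, \eqref{eq:sub1} and \eqref{eq:taylor} confine $z$ to a set of measure $\ll(\delta/TA)^{1/2}(\delta/TB)^{1/2}$. Its proportion of $R$ is therefore
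$$
\ll\rho(A,B):=\frac\delta T\,A^{1/2}\max\{B,B^{-1}\}^{1/2}.
$$
By Proposition~\ref{prop:twopar}, the probability in question is
\begin{align*}
\ll\sum_{A,B}\E\min\{1,\rho(A,B)\beta(R)^2\}
&\ll\sum_{A\ll\delta T}\ \sum_{A^{-1}\ll B\le A}\rho(A,B)^{p/2}\\
&\ll\sum_{A\ll\delta T}(\delta A/T)^{p/2}\ll\delta^p.\qedhere
\end{align*}
\end{proof}

\section{Quasi-null planes and split approximations}\label{s:quasi}

We use the construction of \cite[Lemma~7.1]{KO}. Let $w_1,w_2,w_3\in\wedge^2\M_2(\R)$. The three linear forms $y\mapsto x\wedge w_i\wedge y\in\R$ vanish at $y=x$. So the vector $c(x)$ of signed $3\times3$ minors of their matrix satisfies $x_ic_j(x)=x_jc_i(x)$. It follows that $c(x)=\Phi(x)x$ for a quadratic form $\Phi=\Phi(w_1,w_2,w_3)$.

The map $\Phi$ is trilinear and alternating, and
$$\Phi(\gamma w_1,\gamma w_2,\gamma w_3)\circ\gamma=(\det\gamma)^2\,\Phi(w_1,w_2,w_3)$$
for every linear automorphism $\gamma$ of $\M_2(\R)$. Computing in the basis of $\Lambda$ shows that $\Phi$ has integer coefficients when all $w_i\in\wedge^2\Lambda$. If some $w_i$ is a Pl\"ucker vector of $V$, then $\Phi$ vanishes on $V$.

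For $\theta\in\R/\pi\Z$, the plane $(\cos\theta,\sin\theta)\otimes\R^2$ has the unit Pl\"ucker vector
$$
\mathsf n(\theta)=\cos^2\theta\,e_{12}+\cos\theta\sin\theta\,(e_{14}-e_{23})+\sin^2\theta\,e_{34}.
$$
Write $\theta_{ij}=|\sin(\theta_i-\theta_j)|$. Computing one minor gives $\Phi(e_{12},e_{14}-e_{23},e_{34})=\pm Q$. By direct expansion and the Vandermonde identity,
\begin{equation}\label{eq:vander}
|\mathsf n(\theta_1)\wedge\mathsf n(\theta_2)|=\theta_{12}^2,\qquad
\Phi(\mathsf n(\theta_1),\mathsf n(\theta_2),\mathsf n(\theta_3))=\pm\theta_{12}\theta_{13}\theta_{23}\,Q.
\end{equation}

For $P\in\cS$, put $\bar P=|Q|P/|P|$. When $\eps(P)$ is small, the implicit function theorem gives a linear map $\gamma_P=\mathrm{id}+O(\eps(P))$ with $\bar P=Q\circ\gamma_P$. The next lemma adapts Jarn\'\i k's three-point argument for lattice points on a convex arc.

\begin{lem}[Sparsity of isotropic planes]\label{lem:sparse}
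Let $P\in\cS$ with $\eps(P)$ sufficiently small. Every $P$-isotropic plane has $d(V)\ll\eps(P)$. There are $\ll1+A|P|^{-1/3}$ rational $P$-isotropic planes of scale $A$. In particular,
\begin{equation}\label{eq:recip}
\sum_{\substack{V\ P\text{-isotropic}\\A_1\le|w_V|\le A_2}}\frac1{|w_V|}\ll\frac1{A_1}+|P|^{-1/3}\log\frac{2A_2}{A_1}\qquad(0<A_1\le A_2).
\end{equation}
\end{lem}

\begin{proof}
The plane $\gamma_PV$ is $Q$-isotropic, which gives the first claim. By symmetry, it is enough to count the planes of scale $A$ for which $\gamma_Pw_V$ is a multiple of some $\mathsf n(\theta)$. For three distinct such planes, \eqref{eq:vander} gives $\Phi(w_{V_1},w_{V_2},w_{V_3})=t\bar P$ with $|t|\asymp A^3\theta_{12}\theta_{13}\theta_{23}\ne0$. This form is integral and $P$ is primitive, so $|t|\gg|P|$. Hence, for a small fixed $c>0$, an arc of length $c|P|^{1/3}/A$ contains at most two of the angles.
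\end{proof}

Say that $V$ has \emph{column type} if $|w_r|\le|w_c|$, where $w=w_V$. Transposition exchanges the two summands, so what follows has an analogue for the other type. Let $V$ be quasi-null, of column type and of scale $A$. View $w_c$ as a symmetric $2\times2$ matrix and drop the eigenvalue of smaller absolute value. By \eqref{eq:defect}, this gives
\begin{equation}\label{eq:approx}
w=\rho\,\mathsf n(\theta)+e,\qquad|\rho|\asymp A,\quad|e_c|\ll Ad(V)^2,\quad|e_r|\ll Ad(V).
\end{equation}
We call $\theta$ the angle of $V$.

\begin{lem}[Separation and reconstruction]\label{lem:three}
Let $\eta$ be sufficiently small. Consider distinct quasi-null planes $V_i$ of column type and scale $A$, with angles $\theta_i$.
\begin{enumerate}
\item[(i)] Any two are transverse and satisfy $\theta_{ij}\gg1/A$. Hence there are $O(A)$ quasi-null planes of scale $A$.
\item[(ii)] Any three are isotropic for some $P\in\cS$ with
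$$
|P|\ll\bigl(A\max\theta_{ij}\bigr)^3,\qquad\eps(P)\ll\frac{\max d(V_i)}{(\min_{i\ne j}\theta_{ij})^2}\ll\eta.
$$
Every quadratic form vanishing on the three planes is a multiple of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
The constants in this proof do not depend on $\eta$. Put $w_i=w_{V_i}$ and $d=\max d(V_i)\le\eta A^{-2}$. Since $\mathcal M_c\wedge\mathcal M_r=0$, equations \eqref{eq:vander} and \eqref{eq:approx} give
$$
|w_1\wedge w_2|=|\rho_1\rho_2|\theta_{12}^2+O(A^2d^2).
$$
The left side is an integer. If it were zero, then $\theta_{12}\ll d$. All $2\times2$ minors of the pair $(w_1,w_2)$, in a fixed basis of $\wedge^2\Lambda$, would then be $O(A^2d)=O(\eta)$. These integers would vanish, giving $V_1=V_2$. So the left side is at least $1$. As $A^2d^2\ll\eta^2$, this proves (i).

Expand $\Phi(w_1,w_2,w_3)$ using \eqref{eq:approx}. Since $\Phi$ is alternating and $d\ll\theta_{ij}$,
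$$
\Phi(w_1,w_2,w_3)=tQ+O\bigl(A^3d\max\theta_{ij}\bigr),\qquad|t|\asymp A^3\theta_{12}\theta_{13}\theta_{23}.
$$
The relative error is $\ll d/(\min\theta_{ij})^2\ll\eta$. Thus this integral form is nondegenerate. It vanishes on a rational plane, so it is split over $\mathbb Q$. Dividing by its content and choosing the sign gives $P$. The last claim is the classical fact that three pairwise skew lines in projective $3$-space lie on a unique quadric.
\end{proof}

Call a quasi-null plane \emph{$T$-flat} if $d(V)\le T^{-3/2}$.

\begin{prop}[One split form for all scales]\label{prop:structure}
For large $T$ and every scale $A\le T$, all but $O(A^{199/200})$ of the $T$-flat planes of scale $A$ are $P_T$-isotropic. If $P_T$ does not exist, their total number is $O(A^{199/200})$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:three}(i), we may assume that $A$ is large. By symmetry, we consider only planes of column type. Cut $\R/\pi\Z$ into $O(A^{199/200})$ arcs of length at most $A^{-199/200}$, and discard the planes in arcs containing at most two angles.

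By Lemma~\ref{lem:three}(ii), each remaining plane is isotropic for some $P\in\cS$ with $|P|\ll A^{3/200}$ and $\eps(P)\ll\eta$. There are $O(A^{3/20})$ such forms. Those vanishing on fewer than $A^{4/5}$ of our planes account for $O(A^{19/20})$ planes, which we also discard.

Suppose that $P$ vanishes on at least $A^{4/5}$ of the planes. Their angles are $\gg1/A$ apart, so three of them are pairwise $\gg A^{-1/5}$ apart. Lemma~\ref{lem:three}(ii), applied to these three, returns the same form $P$ and gives
$$\eps(P)\ll T^{-3/2}A^{2/5}\le T^{-11/10}.$$
Also $|P|\ll T^{3/200}$. Hence $P=P_T$ for large $T$.
\end{proof}

Let $\cW_T$ be the set of rational planes with $|w_V|\le T$ that are quasi-null or $P_T$-isotropic. Let $Z_T$ be their union.

\begin{cor}\label{cor:W}
We have $\#\cW_T=o(T)$ and $\sum_{V\in\cW_T}|w_V|^{-1}\ll\log T$. Every $V\in\cW_T$ satisfies $|\disc w_V|^{1/2}\ll|w_V|^{-1}+|w_V|/T$.
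\end{cor}

\begin{proof}
There are $O(A)$ planes of scale $A$ in $\cW_T$, which gives the second claim. Quasi-null planes of scale at least $T^{3/4}$ are $T$-flat. So Proposition~\ref{prop:structure} and Lemma~\ref{lem:sparse} give $\#\cW_T\ll T^{199/200}+T|P_T|^{-1/3}=o(T)$. The last claim follows from \eqref{eq:defect}, since $d(V)\le\eta|w_V|^{-2}$ or $d(V)\ll1/T$.
\end{proof}

\section{The contribution of a split form}\label{s:split}

Put $\kappa(P)=|Q|\fS(P)/|P|$, so that $\fS(P)\mu_P=\kappa(P)\mu_{\bar P}$. We use two published results.

Cassels \cite{Cas} proved that an isotropic integral form in $n$ variables, with coefficients at most $h$ in size, has a nonzero integral zero of size $O_n(h^{(n-1)/2})$.

Heath-Brown \cite[Theorem~7]{HB} proved that, for a fixed nondegenerate integral quaternary form $P$ of square discriminant and a fixed smooth function $f$ with compact support away from $0$,
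\begin{equation}\label{eq:HB}
\sum_{x\in\Lambda,\ P(x)=0}f(x/T)=\fS(P)\Bigl(\int f\,d\mu_P\Bigr)T^2\log T+O_{P,f}(T^2).
\end{equation}
We need \eqref{eq:HB} only to identify a constant.

\begin{prop}\label{prop:split}
There is $B>0$ with the following property. Let $P\in\cS$ with $\eps(P)$ sufficiently small, and put $h=|P|$. Then
\begin{equation}\label{eq:kappa}
\kappa(P)\ll h^{-1/3}.
\end{equation}
For $T\ge h^B$ there is a set $\cF=\cF(P,T)$ of rational $P$-isotropic planes such that:
\begin{enumerate}
\item[(i)] every $V\in\cF$ has $h\le|w_V|\le T$, and $\cF$ contains every rational $P$-isotropic plane with $h^B\le|w_V|\le Th^{-B}$;
\item[(ii)] $\sum_{V\ne V'\in\cF}\#\bigl((\Lambda\smallsetminus\{0\})\cap V\cap V'\cap T\Omega\bigr)\ll T^2/h$;
\item[(iii)] $\sum_{V\in\cF}\area(V\cap S_T)/|w_V|=\kappa(P)\mu_{\bar P}(S_T)\log T+O(T^2h^{-1/4})$.
\end{enumerate}
\end{prop}

\begin{proof}
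Since $\eps(P)$ is small, $h$ is large, and fixed constants can be absorbed into factors $h^{O(1)}$.

\smallskip\noindent\emph{An integral model.}
Take a zero of $P$ given by Cassels' theorem. Complete it to a rational hyperbolic pair, using a basis vector of $\Lambda$ not orthogonal to it. The orthogonal complement is a hyperbolic plane by Witt cancellation, and we repeat the construction there. All numerators and denominators are at most $h^{O(1)}$.

Clearing denominators gives a linear automorphism $M$ of $\M_2(\R)$ such that $M\Lambda\subset\M_2(\Z)$ and $Q\circ M$ is proportional to $P$. The norms of $M^{\pm1}$ and the index $D=[\M_2(\Z):M\Lambda]$ are at most $h^{O(1)}$. The map $\gamma_PM^{-1}$ preserves $\det$ up to a scalar. After composing $M$ with transposition if necessary, it is therefore $x\mapsto g_1xg_2^{\intercal}$ with $|\det g_1|=1$. The norms of $g_1^{\pm1}$ and $g_2^{\pm1}$ are at most $h^{O(1)}$.

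The rational $P$-isotropic planes are
$$V_u=M^{-1}(u\otimes\R^2),\qquad V'_v=M^{-1}(\R^2\otimes v),$$
with $u,v\in\Z^2$ primitive and taken up to sign. The lattice $\Lambda_u=\{y\in\Z^2:u\otimes y\in M\Lambda\}$ contains $D\Z^2$ and depends only on $u$ modulo $D$. The lattice $\gamma_P(\Lambda\cap V_u)=g_1u\otimes g_2\Lambda_u$ has covolume $|g_1u|^2/\varpi(u)$, where
$$\varpi(u)=\bigl(|\det g_2|\,[\Z^2:\Lambda_u]\bigr)^{-1},\qquad h^{-O(1)}\le\varpi(u)\le h^{O(1)}.$$
The planes $V'_v$ have the same description.

Put $Y=h^{B_1}$, where $B_1$ is large compared with all the exponents $O(1)$ in this proof. Take $B$ large compared with $B_1$, and define
$$
\cF=\{V_u:Y\le|g_1u|^2<T/Y\}\cup\{V'_v:Y\le|g_2v|^2<T/Y\}.
$$
Then (i) holds. Distinct planes of the same family meet only at $0$. Also $\Lambda\cap V_u\cap V'_v\subset M^{-1}(\Z\,u\otimes v)$, which has at most $h^{O(1)}T/(|u||v|)$ nonzero points in $T\Omega$. Summing over $|u|,|v|\le h^{O(1)}(T/Y)^{1/2}$ gives at most $h^{O(1)}T^2/Y$. This proves (ii).

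\smallskip\noindent\emph{Summation over a family.}
Let $S$ be $S_T$ or $T\Omega$, and put
$$\phi(\theta)=\area\{y\in\R^2:(\cos\theta,\sin\theta)\otimes y\in\gamma_PS\}.$$
Then
$$
\frac{\area(V_u\cap S)}{|w_{V_u}|}=\frac{\varpi(u)\,\phi(\arg g_1u)}{|g_1u|^2}.
$$
Since $d\mu_Q=dx_1dx_2dx_3/|x_1|=d\theta\,dy$, we have $\int_0^\pi\phi=|\det\gamma_P|\,\mu_{\bar P}(S)$.

The supremum and total variation of $\phi$ are $O(T^2)$. Indeed, every affine line meets $\gamma_PS$ in at most two intervals. So for fixed $y$, the indicator of $(1,\xi)\otimes y\in\gamma_PS$ has variation at most $4$ on $|\xi|\le1$. Integrate over $|y|\ll T$, and do the same for $(\xi,1)\otimes y$.

Count lattice points in convex sectors in each residue class modulo $D$, and detect primitivity by M\"obius inversion. For $\rho\ge1$ and $0\le\theta\le\pi$, this gives
$$
\sum_{\substack{u\text{ primitive},\ |g_1u|<\rho\\0\le\arg g_1u<\theta}}\varpi(u)=\kappa_1\theta\rho^2+O\bigl(h^{O(1)}\rho\log2\rho\bigr),
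$$
where $\kappa_1\ge0$ is independent of $\rho$ and $\theta$. Partial summation in $\theta$ and then in $\rho$ yields
$$
\sum_{V_u\in\cF}\frac{\area(V_u\cap S)}{|w_{V_u}|}=\kappa_1\Bigl(\int_0^\pi\phi\Bigr)\log\frac T{Y^2}+O\bigl(T^2h^{O(1)}Y^{-1/4}\bigr).
$$
Adding the second family, we obtain a constant $\kappa'\ge0$, independent of $S$ and $T$, with
\begin{equation}\label{eq:kprime}
\sum_{V\in\cF}\frac{\area(V\cap S)}{|w_V|}=\kappa'\mu_{\bar P}(S)\log\frac T{Y^2}+O(T^2/h).
\end{equation}

\smallskip\noindent\emph{The constant.}
Fix $P$, take $S=T\Omega$, and let $T\to\infty$. Since $\mu_{\bar P}(T\Omega)\asymp T^2$, comparison of \eqref{eq:kprime} with \eqref{eq:recip} gives $\kappa'\ll h^{-1/3}$.

A nonzero zero of $P$ in $\Lambda\cap T\Omega$ has the form $M^{-1}(k\,u\otimes v)$, with $k\in\Z$ and $|u||v|\ll_PT$. It therefore lies in a rational $P$-isotropic plane of covolume $O_P(T)$. There are $O_P(T)$ such planes, and those outside $\cF$ occupy $O_P(1)$ scales. By Lemmas~\ref{lem:plane}(ii) and~\ref{lem:sparse}, assertion (ii), and \eqref{eq:kprime},
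$$
\#\{x\in\Lambda\cap T\Omega:P(x)=0\}=\kappa'\mu_{\bar P}(\Omega)T^2\log T+O_P(T^2).
$$
Compare this with \eqref{eq:HB} for smooth majorants and minorants of the indicator of $\Omega\smallsetminus\frac12\Omega$. We find $\kappa'=\kappa(P)$, which proves \eqref{eq:kappa}. Finally, $\kappa'\log Y\ll h^{-1/4}$, so \eqref{eq:kprime} implies (iii).
\end{proof}

\section{Points outside the exceptional planes}\label{s:regular}

Since $Q$ is irrational, $H\Lambda$ is dense in $X$ by Ratner's theorem \cite{Rat}; see \cite[Theorem~3.1]{KO}. Shah's theorem on expanding horospherical translates \cite[Theorem~1.4]{Shah} then gives
\begin{equation}\label{eq:shah}
\lim_{T\to\infty}\int_{\R^2}\Psi(z,g_{T,z}\Lambda)\,dz=\int_{\R^2}\int_X\Psi\,dm_X\,dz\qquad(\Psi\in C_c(\R^2\times X)).
\end{equation}
We also use Siegel's formula \cite{Sie}: the $m_X$-mean of $\sum_{0\ne y\in\Delta}f(y)$ is $\int f(y)\,dy$.

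\begin{prop}\label{prop:regular}
We have $\#(\Lambda\cap S_T\smallsetminus Z_T)=C_\Omega(b-a)T^2+o(T^2)$.
\end{prop}

\begin{proof}
We first prove the vague convergence
\begin{equation}\label{eq:vague}
T^{-2}\sum_{x\in\Lambda\smallsetminus Z_T}\delta_{(x/T,\,Q(x))}\longrightarrow\mu_Q\otimes dt
\qquad\text{on }(\M_2(\R)\smallsetminus\{0\})\times\R.
\end{equation}

\smallskip\noindent\emph{Unfolding.}
On the support of a test function, $Q(x/T)=O(T^{-2})$, so we may work near a point of the cone $\{Q=0\}$. The group $\SO(2)\times\SO(2)$ moves that point to a positive multiple of $e_1$, and preserves covolumes, $d(V)$ and the density of $H\Lambda$. After moving $\Lambda$ and $\cW_T$ by the same element, we may work near such a multiple.

There we use the coordinates $r=x_1$ and $z(x)=(-x_3/x_1,-x_2/x_1)$ on the cone, in which $d\mu_Q=r\,dr\,dz$. It is enough to show that
\begin{equation}\label{eq:local}
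T^{-2}\sum_{x\in\Lambda\smallsetminus Z_T}\varphi\bigl(z(x),x_1/T,Q(x)\bigr)\to\int\varphi(z,r,t)\,r\,dz\,dr\,dt
\end{equation}
for continuous $\varphi\ge0$ with compact support in $(-\frac12,\frac12)^2\times(0,\infty)\times\R$.

Take $0\le\psi\in C_c(\R^2)$ of integral $1$, and put
$$F(z,y)=y_1^2\,\psi(y_2,y_3)\,\varphi(z,y_1,Q(y)).$$
This is continuous with compact support, and $\iint F$ is the right side of \eqref{eq:local}. The first three entries of $g_{T,z}x$ are $x_1/T$, $x_2+\zeta x_1$ and $x_3+\xi x_1$. Hence
$$T^2\int F(z,g_{T,z}x)\,dz$$
is an average of $\varphi(z',x_1/T,Q(x))$ over points $z'=z(x)+O(1/T)$. Replacing $\varphi$ by its supremum and infimum over small $z$-neighborhoods, we see that \eqref{eq:local} follows once we prove, for all such $F$, that
\begin{equation}\label{eq:siegel}
\int\sum_{x\in\Lambda\smallsetminus Z_T}F(z,g_{T,z}x)\,dz\to\iint F.
\end{equation}

Choose $\chi\in C_c(X)$ with $\mathbf 1_{\{\alpha\le K\}}\le\chi\le\mathbf 1_{\{\alpha\le2K\}}$, and write $g=g_{T,z}$. By \eqref{eq:shah} and Siegel's formula,
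$$\lim_{K\to\infty}\lim_{T\to\infty}\int\chi(g\Lambda)\sum_{x\in\Lambda}F(z,gx)\,dz=\iint F.$$
Two errors separate this integral from the one in \eqref{eq:siegel}.

\smallskip\noindent\emph{The cusp.}
We claim that $\sum_{x\notin Z_T}F(z,gx)\ll\widehat\alpha(g)$. Apply Lemma~\ref{lem:gon}(i) to $g\Lambda$ and a fixed ball containing the $y$-support of $F$. The claim is clear unless $U=gV$ with $V$ quasi-null. In that case, either $|w_V|\le T$ and the sum is zero, or $|gw_V|\gg|w_V|/T>1$ and the sum is bounded. H\"older's inequality and Theorem~\ref{thm:moment} now give, uniformly in $T$,
$$
\int(1-\chi(g\Lambda))\sum_{x\notin Z_T}F(z,gx)\,dz\ll\bigl(\E\,\widehat\alpha(g)^{3/2}\bigr)^{2/3}\,\Prob(\alpha(g\Lambda)>K)^{1/3}\ll K^{-1/6}.
$$

\smallskip\noindent\emph{The omitted points.}
Fix $K$. Suppose that $x\in\Lambda\cap V$ with $V\in\cW_T$, and that $\chi(g\Lambda)F(z,gx)\ne0$ for some $z$. Then $|x|\ll T$ and $|Q(x)|\ll1$. By \eqref{eq:rescale}, $g$ divides the coordinates $w_{12}$ and $w_{13}$ by $T$. So Lemma~\ref{lem:plane}(iii), applied to $gV$, gives
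$$
(2K)^{-1}\le|gw_V|\ll|w_V|/T+|\disc w_V|^{1/2}.
$$
By Corollary~\ref{cor:W}, either $|w_V|\gg_KT$, or else $|w_V|\ll_K1$ and $d(V)\ne0$. There are $o(T)$ planes of the first kind and $O_K(1)$ of the second. By Lemma~\ref{lem:plane}(i) and (ii), each contains $O_K(T)$ relevant points $x$. Each point has $\int F(z,gx)\,dz\ll T^{-2}$. Therefore
$$\int\chi(g\Lambda)\sum_{x\in\Lambda\cap Z_T}F(z,gx)\,dz\to0.$$
This proves \eqref{eq:siegel}, and hence \eqref{eq:vague}.

\smallskip\noindent\emph{The origin.}
The proof of \eqref{eq:vague} applies equally with $Z_T$ replaced by the union $Z^0_T$ of the quasi-null planes of covolume at most $T$. Hence, for every $L\ge1$, there are $O(L^2)$ points $x\in\Lambda\smallsetminus Z^0_L$ with $L/2<\|x\|\le L$ and $a<Q(x)<b$. For $L\le T$ we have $Z^0_L\subset Z_T$. A dyadic sum then shows that $\Lambda\cap S_T\smallsetminus Z_T$ has $O(\tau^2T^2+1)$ points with $\|x\|\le\tau T$. Apply \eqref{eq:vague} to $\{\tau<\|y\|<1\}\times(a,b)$, whose boundary has measure zero, and let $\tau\to0$.
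\end{proof}

\section{Counting and completion}\label{s:completion}

Write $E_T=\fS(P_T)\mu_{P_T}(S_T)\log T=\kappa(P_T)\mu_{\bar P_T}(S_T)\log T$.

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:regular}, we must show that
\begin{equation}\label{eq:Z}
\#(\Lambda\cap S_T\cap Z_T)=\csing\mathbf 1_{\{0\in(a,b)\}}T^2+E_T+o(T^2).
\end{equation}
Put $m(V)=\area(V\cap S_T)/|w_V|$ and $h=|P_T|$. Let $\cF_T=\cF(P_T,T)$ if $P_T$ exists and $h\le(\log T)^4$, and let $\cF_T=\emptyset$ otherwise. In the latter case $E_T=o(T^2)$, by \eqref{eq:kappa}. For large $T$, the sets $\cI$ and $\cF_T$ are disjoint subsets of $\cW_T$. By Proposition~\ref{prop:split}(iii), the right side of \eqref{eq:Z} is
$$\sum_{V\in\cI\cup\cF_T}m(V)+o(T^2).$$

Since $\#\cW_T=o(T)$, the errors in Lemma~\ref{lem:plane}(ii) sum to $o(T^2)$ over $\cW_T$. Intersections of two planes in $\cF_T$ contribute $o(T^2)$ nonzero points, by Proposition~\ref{prop:split}(ii). Intersections involving a plane of $\cI$ contribute $O(T\cdot\#\cW_T)=o(T^2)$. So the union of the planes in $\cI\cup\cF_T$ has the number of points stated in \eqref{eq:Z}.

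It remains to show that the sum of $m(V)$ over the other planes of $\cW_T$ is $o(T^2)$. Fix $A_0\ge1$. Each of these planes falls into one of four classes, and in each class we use Lemma~\ref{lem:plane}(i).
\begin{enumerate}
\item Planes with $|w_V|\le A_0$. They lie in a fixed finite set and have $d(V)\ne0$. They contribute $O_{A_0}(T)$.
\item Planes with $d(V)>T^{-3/2}$. By Corollary~\ref{cor:W}, they contribute $O(T^{7/4}\log T)$.
\item $T$-flat planes with $|w_V|>A_0$ that are not $P_T$-isotropic. By Proposition~\ref{prop:structure}, they contribute $O(T^2A_0^{-1/200})$.
\item $P_T$-isotropic planes outside $\cF_T$ with $|w_V|>A_0$. If $h>(\log T)^4$, then \eqref{eq:recip} bounds their contribution by $O(T^2(A_0^{-1}+(\log T)^{-1/3}))$. Otherwise \eqref{eq:recip} and Proposition~\ref{prop:split}(i) bound it by $O(T^2(A_0^{-1}+h^B/T+h^{-1/3}\log h))$.
\end{enumerate}
Let $T\to\infty$, so that $h\to\infty$, and then let $A_0\to\infty$. \qed

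\subsection{Proof of Theorem~\ref{thm:criterion}}
For $P\in\cS$, put $F_P=(Q-\bar P)/\eps(P)$. Then $|F_P|=|Q|$, and every limit of $F_P$ as $\eps(P)\to0$ is orthogonal to $Q$. On $\{P=0\}$ we have $Q=\eps(P)F_P$. With $P=P_T$ and $\eps=\eps(P_T)$, it follows that
\begin{equation}\label{eq:E}
T^{-2}E_T=\kappa(P)\log T\cdot\mu_{\bar P}\{x\in\Omega:\ a<\eps T^2F_P(x)<b\}.
\end{equation}
Here $\kappa(P_T)\to0$ by \eqref{eq:kappa}, and $\mu_{\bar P_T}(\Omega)\to C_\Omega$. This already gives $N_\Lambda=o(T^2\log T)$.

\smallskip\noindent\emph{Upper bounds.}
Only multiples of $Q$ vanish on $\{Q=0\}$. So in each of the four charts obtained from $x=r(1,\xi)\otimes(1,\zeta)$ by permuting rows and columns, $F_P\circ\gamma_P^{-1}$ is a polynomial in $(r,\xi,\zeta)$ of degree at most $6$ and norm $\asymp1$. By the Remez inequality, the measure in \eqref{eq:E} is $\ll(\eps T^2)^{-1/6}$. Consequently,
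\begin{equation}\label{eq:quiet}
E_T=o(T^2)\quad\text{along all $T$ with }\eps(P_T)T^2\ge(\log T)^6.
\end{equation}
For the other $T$ we have $\log T\le(\frac12+o(1))\log(1/\eps)$. Hence
$$\limsup_{T\to\infty} T^{-2}E_T\le C_\Omega\,\omega.$$
Also $\liminf T^{-2}E_T=0$. This is clear if $P_T$ fails to exist for arbitrarily large $T$. Otherwise put $T'=1/\eps(P_T)\ge T$. Then $P_{T'}=P_T$, and \eqref{eq:quiet} applies to $T'$.

\smallskip\noindent\emph{Lower bounds.}
Suppose that $\omega>0$. Choose $P_j\in\cS$ with $\eps_j=\eps(P_j)\to0$, with $\frac12\kappa(P_j)\log(1/\eps_j)\to\omega$, and with $F_{P_j}\to F$. By \eqref{eq:kappa}, $|P_j|\ll(\log1/\eps_j)^3$. Fix $t>0$ and put $T_j=(t/\eps_j)^{1/2}$. Then $P_{T_j}=P_j$ for large $j$. Changing variables by $\gamma_{P_j}$ in \eqref{eq:E} and using Fatou's lemma, we obtain
$$
\liminf_jT_j^{-2}E_{T_j}\ge\omega\cdot\mu_Q\{x\in\Omega:a<tF(x)<b\}
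$$
whenever the last measure is positive.

If $a<0<b$, this measure equals $C_\Omega$ for small $t$, which completes (ii). Moreover, $F$ does not vanish identically on the cone. So the measure is positive for a suitable $t$ and one of the intervals $(1,2)$ and $(-2,-1)$. For that interval both \eqref{eq:full} and \eqref{eq:nonsing} fail.

If $\omega=0$, then $E_T=o(T^2)$, which gives \eqref{eq:full}. The number of zeros of $Q$ in $\Lambda\cap T\Omega$ is at least $(\csing+o(1))T^2$, and at most $N_\Lambda(-\tau,\tau;T)$ for every $\tau>0$. It is therefore $(\csing+o(1))T^2$, and \eqref{eq:nonsing} follows. This proves (i).

\smallskip\noindent\emph{Intervals away from zero.}
If $0\notin[a,b]$, then \eqref{eq:E} vanishes unless $\eps T^2\gg1$. By \eqref{eq:kappa} and \eqref{eq:quiet}, $E_T=o(T^2)$ outside the set of $T$ with
$$|P_T|\le(\log T)^4,\qquad 1\ll\eps(P_T)T^2\le(\log T)^6.$$
For large $T$ in this set, put $L=\log(1/\eps(P_T))$. Then $\log T=L/2+O(\log L)$ and $|P_T|\le L^4$. If two distinct forms occur, with values $L\le L'$, then \eqref{eq:gap} gives $2e^{-L}\ge(L')^{-8}$. So the values $L$ grow at least geometrically, and the set has logarithmic density zero. \qed

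\subsection{Proof of Corollary~\ref{cor:third}}
The first assertion follows from \eqref{eq:kappa} and Theorem~\ref{thm:criterion}(i). For the second, we work on $\Z^4$ and write $\widehat P=P/|P|$. Let $P_0=x_1^2+x_2^2-x_3^2-x_4^2$.

We claim that, uniformly for forms $U$ of norm $1$ near $\widehat P_0$ and for large integers $m$, there is $P\in\cS$ with
\begin{equation}\label{eq:special}
|P|\asymp m^6,\qquad|\widehat P-U|\ll m^{-1/2},\qquad\fS(P)\gg|P|^{2/3}.
\end{equation}
By completing squares, $U$ is a positive multiple of $P_0\circ g^{-1}$, with $g$ lower triangular and near the identity. Form an integer matrix $N$ by rounding the entries of $mg$ and placing $1$'s on the superdiagonal. The integer $G=P_0(\operatorname{adj}(N)e_4)$ does not depend on the last row of $N$, and $|G|\asymp m^6$. The cofactor of $N_{41}$ is $-1$. By inclusion--exclusion over the primes dividing $G$, every interval of length $m^{1/2}$ contains an integer coprime to $G$. So we may change $N_{41}$ by at most $m^{1/2}$ to make $n=\det N$ coprime to $G$.

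The integral split form $P=P_0\circ\operatorname{adj}(N)=n^2P_0\circ N^{-1}$ takes the values $G$ and $n^2$, so it is primitive. Since $N=m(g+O(m^{-1/2}))$, it has the first two properties in \eqref{eq:special}. Restricting to zeros in $N\Z_p^4$ and using $P\circ N=n^2P_0$ gives $\sigma_p(P)\ge|n|_p^{-1}\sigma_p(P_0)$. Thus $\fS(P)\ge|n|\fS(P_0)\gg m^4$, which proves the claim.

Start with such a form $P_1$, of large height and with $\widehat P_1$ close to $\widehat P_0$. Given $P_j$, put $\tau_j=\exp(-\frac c2|P_j|^{1/3})$. Obtain $P_{j+1}$ from \eqref{eq:special} with $|U-\widehat P_j|=\tau_j$ and $m=\lceil\tau_j^{-3}\rceil$. The forms $\widehat P_j$ converge to a form $Q$ of signature $(2,2)$, and
$$\eps(P_j)\sim\tau_j,\qquad|P_{j+1}|\asymp\tau_j^{-18}.$$
This $Q$ is irrational by \eqref{eq:gap}, and $\omega>0$ by \eqref{eq:special}. The forms $\pm P_j$ satisfy the required inequality for large $j$.

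Suppose that another $P\in\cS$ of large height has $\eps(P)<\exp(-c|P|^{1/3})$. Choose $j$ with $|P_{j-1}|<|P|\le|P_j|$. Applying \eqref{eq:gap} to $P$ and $P_{j-1}$ gives $\tau_{j-1}\gg|P|^{-2}$, so $|P_j|\ll|P|^{36}$. Applying it to $P$ and $P_j$ then gives $\eps(P)+\eps(P_j)\gg|P|^{-37}$. This is impossible, since both terms are exponentially small in $|P|^{1/3}$. \qed

\subsection{Proof of Corollary~\ref{cor:rect}}
Take $\Lambda=\Z^4$ and
$$
Q=x_1^2+\vartheta x_2^2-x_3^2-\vartheta x_4^2,\qquad\|x\|^2=\max\{x_1^2+\vartheta x_2^2,\ x_3^2+\vartheta x_4^2\}.
$$
Then $C_\Omega=\pi^2/\vartheta$.

Only $T^{1+o(1)}$ integer points of $S_T$ have a zero coordinate. For example, if $x_1=0$ and $x_3$ is fixed, then $x_2^2-x_4^2$ has $O(1)$ possible values. A nonzero value has $T^{o(1)}$ representations, and the value zero is possible for only $O(1)$ choices of $x_3$. Hence $N^\times_\Lambda(a,b;\sqrt Y)$ is $16$ times the number of pairs of eigenvalues being counted, up to $o(Y)$. By Theorem~\ref{thm:criterion}(i), the pair correlation is Poisson exactly when $\omega=0$.

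By \eqref{eq:kappa}, a sequence of forms witnessing $\omega>0$ has $\eps(P)|P|\to0$. Each fixed integral linear relation among the coefficients of $Q$ then eventually holds for $P$. So
$$P=q(x_1^2-x_3^2)+p(x_2^2-x_4^2)$$
with coprime $p,q\ge1$. All such forms lie in $\cS$, and near $Q$ they satisfy $|P|\asymp q$ and $\eps(P)\asymp|\vartheta-p/q|$. By \eqref{eq:kappa} and Legendre's criterion, only convergents $p_n/q_n$ can witness $\omega>0$. For these, $\log(1/\eps(P))\asymp\log q_{n+1}$. It remains to show that $\fS(P)\asymp\tau^*(pq)$.

Let $\ell$ be a prime with $\ell^k\parallel pq$, where $k\ge0$. For odd $\ell$, the form $P$ is equivalent over $\Z_\ell$ to $y_1y_2+\ell^ky_3y_4$. The product of two independent Haar-distributed elements of $\Z_\ell$ has density $(j+1)(1-\ell^{-1})$ at points of valuation $j$. Therefore
$$
\sigma_\ell(P)=(1-\ell^{-1})^3\sum_{j\ge0}(j+1)(j+k+1)\ell^{-j}=\Bigl(1+\frac1\ell\Bigr)\Bigl(1+k\,\frac{\ell-1}{\ell+1}\Bigr).
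$$
For $\ell=2$, the substitution $(x_1\pm x_3,x_2\pm x_4)$ carries $\Z_2^4$ to a lattice between $2\Z_2^4$ and $\Z_2^4$. So the same formula holds up to a bounded factor. The product over all primes gives $\fS(P)\asymp\tau^*(pq)$. \qed

\end{document}
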